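\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\eps}{\varepsilon}
\newtheorem{thm}{Theorem}[section]
\newtheorem{defi}[thm]{Definition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coro}[thm]{Corollary}

\title[Quenching profiles for MEMS]{Symmetry and symmetry breaking of quenching profiles for a parabolic MEMS problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the blow up limits of $\partial_tu-\Delta u=-u^{-p}$ at a quenching point. For solutions which are even and monotone in each coordinate, we classify these limits in every dimension and for every $p>1$. The limit is unique, it is radial in the variables on which it depends, and the quenching is of Type II exactly when the final profile is asymptotic to a singular steady state. The main step is a Liouville theorem which holds for all strictly convex nonlinearities and also covers the supercritical Fujita equation. We then show that monotonicity cannot be removed: for $n\geq3$ and large $p$ there is a smooth self-similar solution in which a thin ring collapses to a point.
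\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The equation
\begin{equation}\label{eqn}
\partial_tu-\Delta u=-u^{-p},\qquad p>1,
\end{equation}
is the basic second order model for the gap between the membrane and the plate of a micro-electro-mechanical system (MEMS), see Esposito--Ghoussoub--Guo \cite{EGG}. A positive solution may reach zero in finite time. This is called \emph{quenching}, and the central problem is to describe the solution near a quenching point.

Put $\alpha:=2/(p+1)$. Wang--Yi \cite{WY} proved an optimal $C^{\alpha,\alpha/2}$ estimate for \eqref{eqn}, together with a compactness theorem and a monotonicity formula. It follows from their work that if $u$ quenches at $(0,0)$, then along subsequences the rescalings
\[u_\lambda(x,t):=\lambda^{-\alpha}u(\lambda x,\lambda^2t),\qquad\lambda\to0,\]
converge to \emph{tangent functions} of the form $(-t)^{\alpha/2}w(x/\sqrt{-t})$. The \emph{profile} $w$ may have zeros, and it solves
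\begin{equation}\label{profile}
\Delta w-\frac y2\cdot\nabla w+\frac\alpha2w=w^{-p}\quad\text{in }\R^n.
\end{equation}
Three questions remain. Which profiles occur? Is the limit unique? What is the quenching rate?

For $n=1$ the only profile is the constant $\kappa:=(p+1)^{1/(p+1)}$, by Fila--Hulshof \cite{FH}. For $n\geq2$ the problem is supercritical. The Pohozaev argument of Giga--Kohn \cite{GK} no longer applies, and \eqref{profile} has the singular solutions
\[c_k\,(y_1^2+\dots+y_k^2)^{\alpha/2},\qquad c_k:=[\alpha(\alpha+k-2)]^{-\frac1{p+1}},\quad 2\leq k\leq n.\]
For the supercritical Fujita equation the three questions were studied by Matano--Merle \cite{MM1,MM2}. Their method is the intersection number, so it is confined to radial solutions. Without radial symmetry, Wang--Wei--Wu \cite{WWW} treat the solutions which are close to the constant profile. The anisotropic singularities constructed in \cite{CMR,MRS} have tangent functions which are radial in fewer variables, and the nonradial quenching solution of Liao--Nguyen \cite{LN} has a constant tangent function. Nonradial homogeneous solutions, which are singular at the origin, were found by Guo--Wei \cite{GW}. We know of no earlier symmetry theorem for general profiles in the supercritical range, and of no smooth profile which is not a radial function of some of the variables.

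In this paper we give both. First we classify the tangent functions, and characterize the rate, for a class of solutions which is preserved by the flow and has no continuous symmetry. Then we construct smooth nonradial profiles outside this class.

\section{Main results}

\begin{defi}
A function on $\R^n$, or on a ball centered at the origin, is \emph{coordinatewise monotone} if it is even in each variable $x_i$ and nondecreasing in each $|x_i|$.
\end{defi}

This is the usual nonradial setting for single point blow up, going back to Friedman--McLeod \cite{FM}. By the maximum principle, the property is preserved by the Cauchy--Dirichlet problem for \eqref{eqn} in a convex domain symmetric in each coordinate, when the boundary value is $1$ and the initial value is at most $1$.

For $I\subset\{1,\dots,n\}$ we write $y_I:=(y_i)_{i\in I}$. We denote by $\mathcal R_k$ the set of positive, nonconstant, nondecreasing functions $W(r)$ of polynomial growth such that $W(|y|)$ solves \eqref{profile} in $\R^k$. The first main result is the following classification.

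\begin{thm}\label{thm main}
Let $n\geq1$ and $p>1$. Let $u$ be a bounded positive classical solution of \eqref{eqn} in $B_2\times(-4,0)$, coordinatewise monotone at each time, with $\liminf_{t\to0}u(0,t)=0$. Then, as $\lambda\to0$, the whole family $u_\lambda$ converges locally uniformly in $\R^n\times(-\infty,0]$ to a single tangent function. Its profile $w$ is one of the following:
\begin{description}
\item[(i)] $w\equiv\kappa$;
\item[(ii)] $w(y)=W(|y_I|)$, where $k:=|I|\geq2$ and $W$ belongs to the set $\mathcal R_k$, which is at most countable;
\item[(iii)] $w(y)=c_k|y_I|^\alpha$, where $k:=|I|\geq2$.
\end{description}
\end{thm}

Here $u(0,t)=\min u(\cdot,t)$. The quenching is of \emph{Type I} if $u(0,t)\geq c(-t)^{\alpha/2}$ for some $c>0$, and of \emph{Type II} otherwise. The next statement is the counterpart of the radial classification in \cite{MM2}.

\begin{coro}\label{coro main}
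In the setting of Theorem \ref{thm main}, $(-t)^{-\alpha/2}u(0,t)\to w(0)$ as $t\to0$, and
\[u(x,0)=\ell|x_I|^\alpha+o(|x|^\alpha)\quad\text{as }x\to0,\]
where $\ell=0$ in case (i) and $\ell>0$ in the other cases. The leading term $\ell|x_I|^\alpha$ determines $w$. The quenching is of Type II if and only if this term is a singular steady state $c_k|x_I|^\alpha$ with $k=|I|\geq2$.
\end{coro}

In particular, in the physical dimension $n=2$ the tangent function is always radial, however anisotropic the domain and the data may be.

The symmetry comes from a Liouville theorem which uses only the convexity of the nonlinearity.

\begin{thm}\label{thm Liouville}
Let $f$ be smooth with $f''>0$ on an open interval, and let $w$ be a smooth coordinatewise monotone solution of
\begin{equation}\label{general}
\Delta w-\frac y2\cdot\nabla w=f(w)\quad\text{in }\R^n,
\end{equation}
such that $w$ and $f(w)$ have polynomial growth. Then $w$ is a function of $|y_I|$ for some $I\subset\{1,\dots,n\}$.
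\end{thm}

This applies to \eqref{profile}. After changing $w$ into $-w$, it also applies to the bounded positive solutions of the Fujita profile equation
\[\Delta w-\frac y2\cdot\nabla w-\frac w{p-1}+w^p=0\]
which are even and nonincreasing in each $|y_i|$, for every $n$ and every $p>1$.

The linearized operator of \eqref{profile} is unstable, so the maximum principle cannot be applied to it in the whole space. We use it in a quadrant $\{y_i>0,y_j>0\}$. There convexity forces $\partial_{ij}w\leq0$. This makes $y_j\partial_iw+y_i\partial_jw$ a positive supersolution, which rules out the Jacobi field generated by rotations. The idea of combining a sign for a mixed derivative with weighted first derivatives appears in Cabr\'e's work \cite{Cabre} on the stability of saddle solutions. For singular profiles we obtain the sign from the parabolic solution, before passing to the limit.

Finally we show that the symmetry fails without monotonicity, even for smooth profiles which are even in each variable. Write $y=(y',y_n)$ and let
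\[\Gamma:=\{|y'|=\sqrt{2(n-2)},\ y_n=0\},\qquad F_*:=(4\pi)^{-\frac{n-2}2}\int_\Gamma e^{-|y|^2/4}\]
be the self-shrinking sphere of codimension two and its Gaussian area.

\begin{thm}\label{thm ring}
Let $n\geq3$. For all sufficiently large $p$, equation \eqref{profile} has a smooth positive solution $w_p$, depending only on $|y'|$ and $|y_n|$, such that $w_p/(1+|y|)^\alpha$ is bounded above and below by positive constants. There are spheres $\Gamma_p=\{|y'|=s_p,\ y_n=0\}$ converging to $\Gamma$ such that, as $p\to\infty$,
\[w_p|_{\Gamma_p}\to e^{\frac12-F_*},\qquad w_p\to2F_*e^{\frac12-F_*}\quad\text{locally uniformly in }\R^n\setminus\Gamma.\]
\end{thm}

Since $F_*>1$, the profile $w_p$ is not radial. Since it tends to infinity, it is not invariant under any translation. The corresponding self-similar solution quenches only at the origin and is of Type I. It is smallest along a thin ring which shrinks, to leading order, by mean curvature. Collapsing tubes of Type II were constructed for the Fujita equation in \cite{DMWZ}; the ring here is exactly self-similar. The proof is a finite dimensional reduction in the manner of \cite{BP,DKM,EMP}.

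We do not decide in which dimensions case (iii) of Theorem \ref{thm main} occurs, and in particular we do not prove that planar quenching is always of Type I. We also leave open whether nonradial smooth profiles exist for $n=2$ or for $p=2$.

\section{Preliminary}

\subsection{Some notations}
Set
\[\A:=\Delta-\frac y2\cdot\nabla,\qquad\rho:=(4\pi)^{-n/2}e^{-|y|^2/4},\qquad D_{ij}:=\{y_i>0,\ y_j>0\}.\]
The operator $\A$ is symmetric in the weighted space $L^2_\rho$, and $H^k_\rho$ are the corresponding Sobolev spaces. Equation \eqref{profile} is \eqref{general} with
\begin{equation}\label{f}
f(w)=w^{-p}-\frac\alpha2w.
\end{equation}
This function is decreasing and strictly convex, with $f(\kappa)=0$ and $f'(\kappa)=-1$. In Sections \ref{sec Liouville} and \ref{sec classification}, the subscripts $i,j$ on $u$ and $w$ denote derivatives.

\subsection{Tangent functions}
We use the following consequence of \cite[Theorems 2.5 and 2.8, Propositions 6.1 and 7.2]{WY}. The last of these is stated for solutions defined on both sides of the singular time, but its proof involves only negative times.

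\begin{prop}\label{prop WY}
Let $u$ be a bounded positive classical solution of \eqref{eqn} in $B_2\times(-4,0)$ with $\liminf_{t\to0}u(0,t)=0$. Then $u\in C^{\alpha,\alpha/2}(\overline{B_1}\times[-1,0])$, so $u_\lambda$ is precompact in $C_{loc}(\R^n\times(-\infty,0])$ as $\lambda\to0$. Every limit has the form $u_0=(-t)^{\alpha/2}w(x/\sqrt{-t})$, where $w\geq0$ is globally $\alpha$-H\"older continuous, $w^{-p}\in L^1_{loc}$, and \eqref{profile} holds in distributions.
\end{prop}

Such a $w$ is smooth where it is positive. Since $\A w\geq-\frac\alpha2w$, the Caccioppoli inequality gives $\nabla w\in L^2_\rho$.

\subsection{An exterior problem}

\begin{lem}\label{lem exterior}
For each $A>0$ there are $R_0,C>0$, depending only on $n$ and $A$, with the following property. Let $R\geq R_0$, $|q|\leq A|y|^{-2}$ and $|h|\leq M|y|^{\alpha-2}$ in $\{|y|>R\}$. Then the equation
\[Pz:=\A z+\Big(\frac\alpha2+q\Big)z=h\quad\text{in }\{|y|>R\}\]
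has a unique solution in $H^1_\rho$ with given Lipschitz boundary values, and
\[|z|\leq C\Big(M+\max_{|y|=R}|z|\Big)|y|^\alpha.\]
If $h=0$ and $z\geq b>0$ on $\{|y|=R\}$, then $z\geq\frac b2(|y|/R)^\alpha$.
\end{lem}
\begin{proof}
Integration by parts gives $\int\rho|y|^2\eta^2\leq16\int\rho|\nabla\eta|^2+4n\int\rho\eta^2$. Hence, for large $R$, $-P$ is coercive on $H^1_\rho$ functions vanishing on $\{|y|=R\}$. This gives existence, uniqueness and the comparison principle. The two bounds follow by comparison with multiples of $\Psi_\pm:=|y|^\alpha\pm|y|^{\alpha-1}$, because $P\Psi_\pm=\pm\frac12|y|^{\alpha-1}+O(|y|^{\alpha-2})$.
\end{proof}

By the Caccioppoli inequality, solutions of polynomial growth belong to $H^1_\rho$, so the lemma applies to them.

\section{Liouville theorem}\label{sec Liouville}

In this section $w$ is a coordinatewise monotone solution of \eqref{general} with $f''>0$, smooth at least away from the origin. Let
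\[L:=\A-f'(w),\qquad Q(\eta):=\int\rho\left(|\nabla\eta|^2+f'(w)\eta^2\right).\]
Differentiating the equation gives
\begin{equation}\label{identities}
Lw_i=\tfrac12w_i,\qquad Lw_{ij}=w_{ij}+f''(w)w_iw_j,\qquad L(y_jw_i)=2w_{ij}.
\end{equation}
If $w$ depends on $y_i$, then $w_i>0$ in $\{y_i>0\}$ by the strong maximum principle.

We recall Picone's inequality. If $\phi>0$ is smooth in $D_{ij}$ and $L\phi\leq-h\phi$, with $h$ continuous and bounded below, then
\begin{equation}\label{Picone}
Q(\eta)\geq\int\rho h\eta^2
\end{equation}
for every Lipschitz function $\eta$ which vanishes outside $D_{ij}$ and has compact support in the region where $w$ is smooth. If the support is compact in $D_{ij}$, this follows from $Q(\eta)=\int\rho\phi^2|\nabla(\eta/\phi)|^2-\int\rho\eta^2L\phi/\phi$. The general case follows by using $(|\eta|-\eps)_+$ and letting $\eps\to0$.

\begin{lem}\label{lem mixed}
Let $w$ be as in Theorem \ref{thm Liouville} and $i\neq j$. Then $w_{ij}\leq0$ in $D_{ij}$.
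\end{lem}
\begin{proof}
We may assume that $w$ depends on $y_i$. Since $w,\A w\in L^2_\rho$, we have $w\in H^2_\rho$. By evenness, $w_{ij}=0$ on $\partial D_{ij}$. Take $\zeta\in C_0^\infty(\R^n)$ and let $\eta:=\zeta(w_{ij})_+$ in $D_{ij}$, extended by zero. In $D_{ij}$ we have $Lw_{ij}\geq w_{ij}$ by \eqref{identities}. Testing this with $\rho\zeta\eta$ gives
\[Q(\eta)\leq-\int\rho\eta^2+\int\rho w_{ij}^2|\nabla\zeta|^2.\]
On the other hand, \eqref{Picone} with $\phi=w_i$ gives $Q(\eta)\geq-\frac12\int\rho\eta^2$. Therefore
\[\frac12\int_{D_{ij}}\rho\zeta^2(w_{ij})_+^2\leq\int\rho w_{ij}^2|\nabla\zeta|^2.\]
The right hand side tends to zero along standard cut-off functions $\zeta\to1$.
\end{proof}

The next lemma allows a singularity at the origin.

\begin{lem}\label{lem rotation}
Let $i\neq j$. Suppose that $\nabla w\in L^2_\rho$, that $w$ depends on both $y_i$ and $y_j$, and that $w_{ij}\leq0$ in $D_{ij}$. Then $y_jw_i=y_iw_j$ in $\R^n\setminus\{0\}$.
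\end{lem}
\begin{proof}
Let $\psi:=y_jw_i-y_iw_j$ and $\phi:=y_jw_i+y_iw_j$. Then $\psi=0$ on $\partial D_{ij}\setminus\{0\}$ and $\phi>0$ in $D_{ij}$. By \eqref{identities},
\[L\psi=0,\qquad L\phi=4w_{ij}\leq0\quad\text{in }D_{ij}.\]
Take $\zeta\in C_0^\infty(\R^n\setminus\{0\})$ with $\zeta=1$ on $\{1/R\leq|y|\leq R\}$ and $|\nabla\zeta|\leq C/|y|$. Apply \eqref{Picone} to $\eta=\zeta\psi$ on $D_{ij}$. Since $L\psi=0$ and $|\psi|\leq2|y||\nabla w|$,
\[4\int_{D_{ij}}\rho\frac{|w_{ij}|}\phi\zeta^2\psi^2\leq Q(\eta)=\int_{D_{ij}}\rho\psi^2|\nabla\zeta|^2\leq C\int_{B_{1/R}\cup B_R^c}\rho|\nabla w|^2.\]
Letting $R\to\infty$ gives $w_{ij}\psi=0$ in $D_{ij}$. Because $f''(w)w_iw_j>0$, the second identity in \eqref{identities} shows that $w_{ij}$ cannot vanish on an open subset of $D_{ij}$. Hence $\psi=0$ in $D_{ij}$, and everywhere by symmetry.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm Liouville}]
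Let $I$ index the variables on which $w$ depends. By the two lemmas, $w$ is invariant under rotations in each $(y_i,y_j)$-plane with $i,j\in I$. Together with the coordinate reflections, these rotations generate the orthogonal group in the variables $y_I$.
\end{proof}

\section{Radial profiles}

From now on $f$ is given by \eqref{f}. The first lemma is a special case of \cite{FH}; we include a short proof.

\begin{lem}\label{lem 1D}
For $n=1$, the only coordinatewise monotone profile in Proposition \ref{prop WY} is $\kappa$.
\end{lem}
\begin{proof}
If $w(0)=0$, then $w^{-p}\geq c|y|^{-\alpha p}$, which is not integrable since $\alpha p>1$. So $w$ is smooth and bounded below. Suppose it is not constant. Then $w'$ has exactly one zero, so by Sturm--Liouville theory $1/2$ is the second largest eigenvalue of $L$ in $L^2_\rho$. The function $\Lambda:=\alpha w-yw'$ satisfies $L\Lambda=\Lambda$ and $\Lambda(0)>0$, so it is the positive ground state. Testing $Lw''=w''+f''(w)(w')^2$ with $\rho\Lambda$ gives $\int\rho\Lambda f''(w)(w')^2=0$, a contradiction.
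\end{proof}

In the rest of this section $k\geq2$ and $\varrho(r):=r^{k-1}e^{-r^2/4}$. The radial equation is $(\varrho W')'=\varrho f(W)$.

\begin{lem}\label{lem singular}
If a profile in Proposition \ref{prop WY} is a nondecreasing radial function $W$ on $\R^k$, with $W(0)=0$ and $W>0$ elsewhere, then $W=c_kr^\alpha$.
\end{lem}
\begin{proof}
The equation holds across the origin, so $\varrho W'=\int_0^r\varrho f(W)$. For small $r$, monotonicity gives $W'\geq crW^{-p}$. Hence $W\geq cr^\alpha$, and then $W'\leq Cr^{\alpha-1}$. Thus, as $\tau\to-\infty$, the function $\omega(\tau):=e^{-\alpha\tau}W(e^\tau)$ is bounded above and away from zero, and $\omega'$ is bounded. It solves
\[\omega''+\Big(k-2+2\alpha-\frac{e^{2\tau}}2\Big)\omega'+G'(\omega)=0,\qquad G(\omega):=\frac{\alpha(\alpha+k-2)}2\omega^2+\frac{\omega^{1-p}}{p-1}.\]
Near $-\infty$ the damping coefficient is at least $\alpha$, so the bounded function $H:=\frac12(\omega')^2+G(\omega)$ satisfies $H'\leq-\alpha(\omega')^2$. Hence $\omega'\in L^2$ near $-\infty$. As $\omega''$ and $\omega'''$ are bounded there, $\omega',\omega''\to0$, and so $\omega\to c_k$. Therefore $H\leq G(c_k)=\min G$ near $-\infty$, which forces $\omega\equiv c_k$.
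\end{proof}

\begin{lem}\label{lem limit}
For $W\in\mathcal R_k$ the limit $\ell(W):=\lim_{r\to\infty}r^{-\alpha}W(r)$ exists in $(0,\infty)$. The map $\ell$ is injective and does not take the value $c_k$.
\end{lem}
\begin{proof}
Lemma \ref{lem mixed} says that $W'/r$ is nonincreasing. So, with $a:=W(0)$,
\begin{equation}\label{quadratic}
0<W'(r)/r\leq W''(0)=f(a)/k.
\end{equation}
In particular $a<\kappa$. Also $\varrho W'\to0$ at infinity, so $\int_0^\infty\varrho f(W)=0$, and $W(r_1)>\kappa$ for some $r_1$. For $r\geq r_1$,
\[\varrho W'=-\int_r^\infty\varrho f(W)\geq-f(W(r))\int_r^\infty\varrho\geq-\frac2r\varrho(r)f(W(r)).\]
Multiplying by $(p+1)W^p/\varrho$, we find that
\begin{equation}\label{growth}
r^{-2}\left(W^{p+1}-\kappa^{p+1}\right)\ \text{ is nondecreasing on }[r_1,\infty).
\end{equation}
Thus $W\geq cr^\alpha$. Lemma \ref{lem exterior} with $q=-W^{-p-1}$ gives $W\leq Cr^\alpha$ for large $r$, and the limit exists by \eqref{growth}.

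The difference $z$ of two elements of $\mathcal R_k\cup\{c_kr^\alpha\}$ solves $Pz=0$ with $q=O(r^{-2})$. If $z=o(r^\alpha)$, the last claim of Lemma \ref{lem exterior} gives $z(R)=0$ for every large $R$. Hence $z\equiv0$.
\end{proof}

For the Fujita equation, the countability of radial profiles was obtained through analyticity by Pol\'a\v cik--Quittner \cite{PQ}. We use analyticity in the same way.

\begin{lem}\label{lem countable}
The set $\mathcal R_k$ is at most countable.
\end{lem}
\begin{proof}
Let $W_a$ be the regular radial solution with $W_a(0)=a$, and let $S:=\{a:W_a\in\mathcal R_k\}$. By \eqref{quadratic}, $S$ is a relatively closed subset of $(0,\kappa)$.

\textbf{Step 1.} Each $a_0\in S$ is either isolated in $S$ or interior to $S$.

Write $W=W_{a_0}$. By \eqref{growth} there are $c,r_1>0$ such that $W_a^{p+1}\geq\kappa^{p+1}+cr^2$ on $[r_1,\infty)$ for all $a\in S$ near $a_0$. Fix a large $R\geq r_1$. The function $W+z$ is a solution on $[R,\infty)$ if and only if
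\[\A z+\Big(\frac\alpha2+pW^{-p-1}\Big)z=(W+z)^{-p}-W^{-p}+pW^{-p-1}z.\]
Near $z=0$, the right hand side is an analytic map, vanishing to second order, from the space with norm $\sup r^{-\alpha}|z|$ into the space with norm $\sup r^{2-\alpha}|h|$. By Lemma \ref{lem exterior} and the analytic implicit function theorem, for $b$ near $W(R)$ there is a solution $Z_b$ on $[R,\infty)$ with $Z_b(R)=b$, which depends analytically on $b$ in the first norm and equals $W$ for $b=W(R)$. Hence
\[\Phi(a):=W_a'(R)-Z_{W_a(R)}'(R)\]
is analytic near $a_0$.

If $a\in S$ is near $a_0$, the uniqueness in Lemma \ref{lem exterior} gives $W_a=Z_{W_a(R)}$ on $[R,\infty)$, so $\Phi(a)=0$. Conversely, suppose $\Phi(a)=0$ with $a$ near $a_0$. Then $W_a$ is global and has polynomial growth. On $[0,R]$ we have $W_a'/r>0$ by continuity in $a$. On $[R,\infty)$ we have $W_a>\kappa$, so $\varrho W_a'=-\int_r^\infty\varrho f(W_a)>0$. Thus $a\in S$. So near $a_0$ the set $S$ is the zero set of $\Phi$, which proves the claim.

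\textbf{Step 2.} The set $S$ has no interior point.

Otherwise, by Step 1, its interior is open and closed in $(0,\kappa)$, so $S=(0,\kappa)$. Let $a\to\kappa$ and put $\delta:=f(a)/k$. Then $(W_a-\kappa)/\delta$ converges locally uniformly to $h:=\frac12(r^2-2k)$, which solves the linearized equation $\A h=-h$. By \eqref{quadratic} the quotient is bounded by $C(1+r^2)$. Testing the equation of $W_a$ with $h$ gives
\[\int_0^\infty\varrho\,h\,\big[f(W_a)+W_a-\kappa\big]=0.\]
The bracket is the second order Taylor remainder of $f$ at $\kappa$. Dividing by $\delta^2$ and passing to the limit, we get $\int_0^\infty\varrho h^3=0$. But $\int_0^\infty\varrho h^3=8k\int_0^\infty\varrho>0$.

Hence $S$ is discrete, and therefore countable.
\end{proof}

\section{Classification of tangent functions}\label{sec classification}

Let $u$ be as in Theorem \ref{thm main}. If $u_i\equiv0$ for some $i$, we discard the variable $x_i$. If no variable remains, then $u=\kappa(-t)^{\alpha/2}$. So we assume that $u_i\not\equiv0$ for every $i$.

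\begin{lem}\label{lem parabolic}
There are $t_0\in(-1,0)$ and $K>0$ such that, for $i\neq j$,
\[u_{ij}\leq Ku_i\quad\text{in }(B_{1/2}\cap D_{ij})\times[t_0,0).\]
\end{lem}
\begin{proof}
In $\{x_i>0\}$ we have $u_i\geq0$ and $(\partial_t-\Delta)u_i=pu^{-p-1}u_i\geq0$. By the strong maximum principle, comparison with a caloric function and Hopf's lemma, there are $t_0$ and $c>0$ such that
\[u_i\geq cx_i\quad\text{in }(B_{3/4}\cap\{x_i>0\})\times[t_0,0)\]
for every $i$. Hence $u\geq c|x|^2/2$ in $B_{3/4}\times[t_0,0)$. By parabolic regularity, the third derivatives of $u$ are then bounded near $\partial B_{1/2}\times[t_0,0)$, as well as on $\overline{B_{1/2}}\times\{t_0\}$.

Since $u_{ij}=0$ on $\{x_i=0\}$ and on $\{x_j=0\}$, we get $u_{ij}\leq Cx_i\leq Ku_i$ on the parabolic boundary of $(B_{1/2}\cap D_{ij})\times(t_0,0)$. Inside this set,
\[(\partial_t-\Delta-pu^{-p-1})(u_{ij}-Ku_i)=-p(p+1)u^{-p-2}u_iu_j\leq0.\]
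The potential is bounded on each time interval $[t_0,t_1]$ with $t_1<0$, so the maximum principle applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm main}]
Let $u_0$ be a tangent function. Its profile $w$ is coordinatewise monotone. Let $I$ index the variables on which $w$ depends, put $k=|I|$, and regard $w$ as a function on $\R^k$. If $k\leq1$, then $w\equiv\kappa$ by Lemma \ref{lem 1D}. Assume $k\geq2$.

\textbf{Step 1.} $w>0$ in $\R^k\setminus\{0\}$.

Otherwise $w(y^*)=0$ at a point with $y_i^*>0$ for some $i\in I$. By monotonicity, $w(he_i)=0$ for $0\leq h\leq y_i^*$. For such $h>0$ let
\[z(x,t):=u_0(x+he_i,t)-u_0(x,t).\]
In the half space $\{x_i>-h/2\}$ this function is continuous and nonnegative. It is also supercaloric there, because $u^{-p}$ is decreasing in $u$. As $z(0,-1)=0$, the strong maximum principle gives $z(\cdot,-1)\equiv0$ in this half space. Since $h$ is arbitrary, $w$ does not depend on $y_i$, a contradiction.

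\textbf{Step 2.} $w$ is radial in $\R^k$.

After rescaling, Lemma \ref{lem parabolic} reads $\partial_{ij}u_\lambda\leq K\lambda\,\partial_iu_\lambda$. Passing to the limit in distributions gives $w_{ij}\leq0$ in $D_{ij}$. By Step 1, $w$ is smooth away from the origin. So Lemma \ref{lem rotation} applies to every pair of indices in $I$, and $w=W(|y_I|)$.

If $W(0)>0$, then $W\in\mathcal R_k$. If $W(0)=0$, then $W=c_kr^\alpha$ by Lemma \ref{lem singular}.

\textbf{Step 3.} The tangent function is unique.

The curve $\lambda\mapsto u_\lambda$ is continuous and precompact. So its set of limit points as $\lambda\to0$ is a connected metric space. By the previous steps and Lemma \ref{lem countable}, this set is countable. Hence it is a single point.
\end{proof}

\begin{proof}[Proof of Corollary \ref{coro main}]
The convergence at the point $(0,-1)$ gives the first claim. So the quenching is of Type II exactly when $w(0)=0$, that is, in case (iii). By continuity and Lemma \ref{lem limit}, $u_0(x,0)=\ell|x_I|^\alpha$, where $\ell$ is $0$, $\ell(W)$ or $c_k$ in the three cases. The uniform convergence on $\{t=0\}$ gives the expansion of $u(x,0)$. The remaining claims follow from the second assertion of Lemma \ref{lem limit}.
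\end{proof}

\section{Nonradial profiles}

In this section we prove Theorem \ref{thm ring}. All functions depend only on $x=(x_1,x_2):=(|y'|,y_n)$ and are even in $x_2$. On such functions,
\[\A=\Delta_x+b(x)\cdot\nabla_x,\qquad b(x)=\Big(\frac{n-2}{x_1}-\frac{x_1}2,\,-\frac{x_2}2\Big),\]
and the Gaussian measure is
\[\rho\,dy=\frac{F(x)}{4\pi}\,dx,\qquad F(x):=(4\pi)^{-\frac{n-2}2}|\mathbb S^{n-2}|\,x_1^{n-2}e^{-|x|^2/4}.\]
Let $s_*:=\sqrt{2(n-2)}$. Then $b(s_*,0)=0$ and $F(s_*,0)=F_*$. By Stone's computation \cite{Stone} of the Gaussian areas of spheres,
\[\sqrt2<F_*\leq\sqrt{2\pi/e}<1.53.\]
Fix $\tau\in(0,0.1)$ such that $1.35<F(s,0)<1.55$ for $|s-s_*|\leq\tau$. The parameters of the construction are
\begin{equation}\label{box}
\beta\in[0.8,1.1],\qquad s\in[s_*-\tau,s_*+\tau],
\end{equation}
and we set
\[\eps:=e^{-\beta p/2},\qquad\xi:=(s,0),\qquad d:=|x-\xi|.\]
All constants, and all terms $o(1)$ as $p\to\infty$, are uniform in \eqref{box}.

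We look for $w=(p\eps^2)^{1/(p+1)}(1+v/p)$. Then \eqref{profile} becomes
\begin{equation}\label{v eqn}
\A v+\frac\alpha2(p+v)=\eps^{-2}E(v),\qquad E(v):=(1+v/p)^{-p}.
\end{equation}

\subsection{The core}
Let $\phi$ solve $\phi''+\phi'/r=E(\phi)$ with $\phi(0)=\phi'(0)=0$. As $p\to\infty$, it converges in $C^2_{loc}$ to the Liouville solution $\phi_\infty=2\log(1+r^2/8)$, which satisfies $r\phi_\infty'\to4$ as $r\to\infty$ and $\int_{\R^2}e^{-\phi_\infty}=8\pi$.

\begin{lem}\label{lem core}
Let $\delta:=0.08$. For large $p$ and $0\leq r\leq e^{0.55p}$, we have $E(\phi(r))\leq C(1+r)^{-2-\delta}$.
\end{lem}
\begin{proof}
Choose $r_1>1$ with $r_1\phi_\infty'(r_1)>3.9$. Since $r\phi'$ is increasing, for large $p$ we have $\phi\geq3.9\log(r/r_1)$ when $r\geq r_1$. In the given range, $t:=\frac2p\log(r/r_1)$ is at most $1.1$. On $[0,1.1]$ we have $\log(1+1.95t)\geq1.04t$, by concavity and because $e^{1.144}<3.145$. Hence $E(\phi)\leq e^{-1.04pt}=(r/r_1)^{-2.08}$ for $r\geq r_1$. For $r\leq r_1$ use $E(\phi)\leq1$.
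\end{proof}

Since $r\phi'=\int_0^rtE(\phi(t))\,dt$, it follows that $r\phi'-r\phi_\infty'\to0$ uniformly on $[0,1/\eps]$. In particular $\phi'\leq C/(1+r)$ there, and
\begin{equation}\label{core asymptotics}
\phi(1/\eps)=(2\beta+o(1))p,\qquad\int_0^{1/(2\eps)}(\phi')^2r\,dr=(8\beta+o(1))p.
\end{equation}

\subsection{The projected problem}
Let $\chi\geq0$ be a smooth nonincreasing function, equal to $1$ on $[0,1/2]$ and to $0$ on $[1,\infty)$. Put
\[\langle y\rangle:=(1+|y|^2)^{1/2},\qquad g:=\langle y\rangle^\alpha,\qquad m:=\min\{\eps+d,1\},\]
and define the approximate solution $v_0$ by
\[p+v_0:=\chi(d)\big(p+\phi(d/\eps)\big)+(1-\chi(d))\big(p+\phi(1/\eps)\big)g.\]
We use the norms
\[\|\psi\|:=\sup\frac{|\psi|}{m^{1/2}g},\qquad\|h\|_*:=\sup\frac{m^{3/2}\langle y\rangle^2|h|}g.\]

We have $cpg\leq p+v_0\leq Cpg$, and $v_0\geq\phi(d/\eps)$ for $d\leq1$. Let $V:=-\eps^{-2}E'(v_0)$. Since $g^{p+1}=\langle y\rangle^2$, Lemma \ref{lem core} gives
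\begin{equation}\label{V bound}
V+g^{-1}\eps^{-2}E(v_0)\leq C\eps^\delta m^{-2-\delta}\langle y\rangle^{-2}.
\end{equation}
The error $\mathcal E:=\A v_0+\frac\alpha2(p+v_0)-\eps^{-2}E(v_0)$ satisfies
\begin{equation}\label{error}
\|\mathcal E\|_*\leq C.
\end{equation}
Indeed, for $d\leq1/2$ it equals $b\cdot\nabla v_0+\frac\alpha2(p+v_0)=O(1/m)$. For $1/2\leq d\leq1$, the two functions glued in $v_0$ differ by $O(1)$ in $C^2$, because $g-1=O(1/p)$ in $C^2$ there. For $d\geq1$ we use \eqref{V bound} and $(\A+\frac\alpha2)g=O(\alpha g\langle y\rangle^{-2})$.

Fix a nonzero radial function $0\leq\Theta_0\in C_0^\infty(\{|y|<1/4\})$. Its support does not meet $\{d\leq1\}$. For $X\in\R^2$ put $\Theta(X):=X_1\chi(|X|)$, and let $\Theta_1(x):=\eps^{-3/2}\Theta((x-\xi)/\eps)$. The following linear result is proved in Appendix \ref{appendix}.

\begin{prop}\label{prop linear}
For large $p$ and each $h$ with $\|h\|_*<\infty$, there is a unique triple $(\psi,\mu_0,\mu_1)$, with $\|\psi\|<\infty$ and $\mu_0,\mu_1\in\R$, such that
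\begin{equation}\label{linear}
\A\psi+\Big(\frac\alpha2+V\Big)\psi=h+\mu_0\Theta_0+\mu_1\Theta_1,\qquad\psi(\xi)=\partial_1\psi(\xi)=0.
\end{equation}
Moreover $\|\psi\|+|\mu_0|+|\mu_1|\leq C\|h\|_*$.
\end{prop}

Let $N(\psi):=\eps^{-2}[E(v_0+\psi)-E(v_0)-E'(v_0)\psi]$. If $\|\psi\|\leq M$ and $p$ is large, then $|\psi|/(p+v_0)\leq CM/p$. Hence
\begin{equation}\label{comparable}
E(v_0+\psi)\leq C_ME(v_0),\qquad\eps^{-2}E''(v_0+\psi)\leq C_MV/g.
\end{equation}
By \eqref{V bound}, and because $(\eps/m)^\delta m^{1/2}\leq\eps^\delta$, this gives
\[\|N(\psi)-N(\tilde\psi)\|_*\leq C_M\eps^\delta\|\psi-\tilde\psi\|\quad\text{for }\|\psi\|,\|\tilde\psi\|\leq M.\]
In view of \eqref{error}, for a fixed large $M$ and all large $p$ we can solve \eqref{linear} with $h=N(\psi)-\mathcal E$ by the contraction principle in $\{\|\psi\|\leq M\}$. The function $v:=v_0+\psi$ is smooth and satisfies
\begin{equation}\label{projected}
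\A v+\frac\alpha2(p+v)=\eps^{-2}E(v)+\mu_0\Theta_0+\mu_1\Theta_1,\qquad|\mu_0|+|\mu_1|\leq C.
\end{equation}
By uniqueness and local elliptic estimates, $\mu_0$ and $\mu_1$ are continuous in $(\beta,s)$. Interior estimates on balls of radius $m/4$ give
\begin{equation}\label{gradient}
|\nabla\psi|\leq Cm^{-1/2}\quad\text{for }d\leq1/2.
\end{equation}

\subsection{Proof of Theorem \ref{thm ring}}
It remains to choose $(\beta,s)$ so that $\mu_0=\mu_1=0$.

\textbf{Step 1.} The multiplier $\mu_0$.

Integrate \eqref{projected} against $\rho$, using $\int\rho\,\A v=0$. By \eqref{core asymptotics} and dominated convergence,
\[\frac\alpha2\int\rho\,(p+v)=1+2\beta+o(1).\]
Next, $\psi(\xi+\eps X)\to0$ locally uniformly in $X$. So by \eqref{V bound}, \eqref{comparable} and dominated convergence in the variable $X$,
\[\int\rho\,\eps^{-2}E(v)=\frac{F(\xi)}{4\pi}\int_{\R^2}e^{-\phi_\infty}+o(1)=2F(\xi)+o(1).\]
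Finally $\int\rho\,\Theta_1=O(\eps^{1/2})$. Therefore
\begin{equation}\label{mu0}
\mu_0\int\rho\,\Theta_0=1+2\beta-2F(\xi)+o(1).
\end{equation}
For large $p$, this is negative when $\beta=0.8$ and positive when $\beta=1.1$.

\textbf{Step 2.} The multiplier $\mu_1$.

Multiply \eqref{projected} by $\partial_1v$ and integrate with respect to $dx$ over the disc $B:=\{d<1/2\}$. In $B$ we have $|\nabla v|\leq C/m$ and $\alpha(p+v)\leq C$, so the term $\frac\alpha2(p+v)\partial_1v$ contributes $O(1)$. The terms $\Delta_xv\,\partial_1v$ and $\eps^{-2}E(v)\partial_1v$ are divergences. Their boundary integrals are $O(1)$ by \eqref{V bound}, \eqref{comparable} and \eqref{gradient}.

For the drift term we use $b(x)=(b_1(\xi),0)+O(d)$, together with \eqref{gradient} and \eqref{core asymptotics}:
\[\int_B(b\cdot\nabla v)\,\partial_1v=b_1(\xi)\int_B(\partial_1v_0)^2+O(1)=8\pi\beta p\,b_1(\xi)+o(p).\]
On the right hand side, $\Theta_0=0$ in $B$, and
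\[\int_B\Theta_1\partial_1v=\eps^{-1/2}(K_0+o(1)),\qquad K_0:=\int_{\R^2}\Theta\,\partial_1\phi_\infty>0.\]
Hence
\begin{equation}\label{mu1}
\frac{K_0+o(1)}{8\pi\beta p\,\eps^{1/2}}\,\mu_1=\frac{n-2}s-\frac s2+o(1).
\end{equation}
For large $p$, this is positive when $s=s_*-\tau$ and negative when $s=s_*+\tau$.

\textbf{Step 3.} Conclusion.

By the Poincar\'e--Miranda theorem, $\mu_0=\mu_1=0$ at some point $(\beta_p,s_p)$ of \eqref{box}. Then $v$ solves \eqref{v eqn}, and $w_p:=(p\eps^2)^{1/(p+1)}(1+v/p)$ is a smooth solution of \eqref{profile} comparable to $g$.

By \eqref{mu1} and \eqref{mu0}, $s_p\to s_*$ and $\beta_p\to F_*-\frac12$. Hence $(p\eps^2)^{1/(p+1)}\to e^{1/2-F_*}$. Moreover $v(\xi)=0$, while by \eqref{core asymptotics} we have $1+v/p\to2F_*$ locally uniformly away from $\Gamma$. This gives the two limits in the theorem. \qed

\appendix

\section{The linear problem}\label{appendix}

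\begin{proof}[Proof of Proposition \ref{prop linear}]
We first prove the estimate. If it fails, there are solutions of \eqref{linear}, along a sequence $p\to\infty$, with
\[\|\psi\|+|\mu_0|+|\mu_1|=1,\qquad\|h\|_*\to0.\]
We pass to subsequences freely. In particular $\xi$, $\mu_0$ and $\mu_1$ converge.

\textbf{Step 1.} The core.

The functions $\eps^{-1/2}\psi(\xi+\eps X)$ converge in $C^1_{loc}(\R^2)$ to a solution of
\[\Delta\tilde\psi+e^{-\phi_\infty}\tilde\psi=\bar\mu_1\Theta,\qquad|\tilde\psi|\leq(1+|X|)^{1/2},\]
where $\bar\mu_1=\lim\mu_1$. By the normalization and evenness, $\tilde\psi(0)=0$ and $\nabla\tilde\psi(0)=0$. Test this equation on large discs with $\partial_1\phi_\infty=O(|X|^{-1})$, which solves the homogeneous equation. The boundary terms tend to zero, so $\bar\mu_1K_0=0$ and $\bar\mu_1=0$.

In the Fourier mode $j\geq0$, the regular solutions of the homogeneous equation are the multiples of
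\[r^j\Big(j+\frac{8-r^2}{8+r^2}\Big).\]
The modes $j=0,1$ of $\tilde\psi$ vanish by the conditions at the origin, and the modes $j\geq2$ vanish by the growth bound. So $\tilde\psi=0$.

\textbf{Step 2.} The outer region.

By \eqref{V bound}, away from the limiting sphere $\psi$ converges locally uniformly to a bounded solution of $\A\psi_\infty=\bar\mu_0\Theta_0$, where $\bar\mu_0=\lim\mu_0$. This solution tends to zero at the sphere, which has codimension two and is therefore removable. Integrating against $\rho$ gives $\bar\mu_0=0$. Then $\int\rho|\nabla\psi_\infty|^2=0$, so $\psi_\infty=0$. By Lemma \ref{lem exterior} with $q=V$, it follows that $\sup_{|y|\geq R}|\psi|/g\to0$ for a fixed large $R$.

\textbf{Step 3.} The neck.

We now know that $\|\psi\|\to1$. By Steps 1 and 2, points where $|\psi|\geq\frac12m^{1/2}g$ lie at a distance $d_p$ from $\xi$ with $d_p\to0$ and $d_p/\eps\to\infty$. By \eqref{V bound}, the functions $d_p^{-1/2}\psi(\xi+d_pX)$ converge to a nonzero harmonic function on $\R^2\setminus\{0\}$ which is bounded by $|X|^{1/2}$. Its singularity is removable, so it is constant, and hence zero. This contradiction proves the estimate.

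\textbf{Step 4.} Existence.

Fix a large $p$. Since $V$ is bounded, $\mathcal L:=\A+\frac\alpha2+V$ is self-adjoint with compact resolvent on the symmetric functions in $L^2_\rho$. Let
\[\mathcal Y:=\{h:\|h\|_*<\infty\},\qquad\mathcal X:=\{\psi\in H^2_\rho:\mathcal L\psi\in\mathcal Y\}.\]
The space $\mathcal Y$ is dense in the symmetric part of $L^2_\rho$, so $\mathcal L:\mathcal X\to\mathcal Y$ is Fredholm of index zero. By elliptic regularity and Lemma \ref{lem exterior}, each $\psi\in\mathcal X$ is $C^1$ and has $\|\psi\|<\infty$. Problem \eqref{linear} adds two scalar unknowns and two scalar conditions, so it also has index zero. It is injective by the estimate, and hence uniquely solvable.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BP} S. Baraket and F. Pacard, \emph{Construction of singular limits for a semilinear elliptic equation in dimension 2}, Calc. Var. Partial Differential Equations 6 (1998), 1--38.

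\bibitem{Cabre} X. Cabr\'e, \emph{Uniqueness and stability of saddle-shaped solutions to the Allen--Cahn equation}, J. Math. Pures Appl. 98 (2012), 239--256.

\bibitem{CMR} C. Collot, F. Merle and P. Rapha\"el, \emph{Strongly anisotropic type II blow up at an isolated point}, J. Amer. Math. Soc. 33 (2020), 527--607.

\bibitem{DKM} M. del Pino, M. Kowalczyk and M. Musso, \emph{Singular limits in Liouville-type equations}, Calc. Var. Partial Differential Equations 24 (2005), 47--81.

\bibitem{DMWZ} M. del Pino, M. Musso, J. Wei and Y. Zhou, \emph{Collapsing-tube type II blow-up for the energy-supercritical heat equation}, arXiv:2607.16733.

\bibitem{EGG} P. Esposito, N. Ghoussoub and Y. Guo, \emph{Mathematical analysis of partial differential equations modeling electrostatic MEMS}, Courant Lecture Notes 20, Amer. Math. Soc., 2010.

\bibitem{EMP} P. Esposito, M. Musso and A. Pistoia, \emph{Concentrating solutions for a planar elliptic problem involving nonlinearities with large exponent}, J. Differential Equations 227 (2006), 29--68.

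\bibitem{FH} M. Fila and J. Hulshof, \emph{A note on the quenching rate}, Proc. Amer. Math. Soc. 112 (1991), 473--477.

\bibitem{FM} A. Friedman and B. McLeod, \emph{Blow-up of positive solutions of semilinear heat equations}, Indiana Univ. Math. J. 34 (1985), 425--447.

\bibitem{GK} Y. Giga and R. V. Kohn, \emph{Asymptotically self-similar blow-up of semilinear heat equations}, Comm. Pure Appl. Math. 38 (1985), 297--319.

\bibitem{GW} Z. Guo and J. Wei, \emph{Rupture solutions of an elliptic equation with a singular nonlinearity}, Proc. Roy. Soc. Edinburgh Sect. A 144 (2014), 905--924.

\bibitem{LN} H.-L. Liao and V. T. Nguyen, \emph{Nonradial quenching profile for a MEMS model}, arXiv:2510.15246.

\bibitem{MM1} H. Matano and F. Merle, \emph{On nonexistence of type II blowup for a supercritical nonlinear heat equation}, Comm. Pure Appl. Math. 57 (2004), 1494--1541.

\bibitem{MM2} H. Matano and F. Merle, \emph{Classification of type I and type II behaviors for a supercritical nonlinear heat equation}, J. Funct. Anal. 256 (2009), 992--1064.

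\bibitem{MRS} F. Merle, P. Rapha\"el and J. Szeftel, \emph{On strongly anisotropic type I blowup}, Int. Math. Res. Not. (2020), 541--606.

\bibitem{PQ} P. Pol\'a\v cik and P. Quittner, \emph{On the multiplicity of self-similar solutions of the semilinear heat equation}, Nonlinear Anal. 191 (2020), 111639.

\bibitem{Stone} A. Stone, \emph{A density function and the structure of singularities of the mean curvature flow}, Calc. Var. Partial Differential Equations 2 (1994), 443--480.

\bibitem{WWW} K. Wang, J. Wei and K. Wu, \emph{A Liouville theorem for supercritical Fujita equation and its applications}, arXiv:2501.03574.

\bibitem{WY} K. Wang and G. Yi, \emph{Blow up analysis for a parabolic MEMS problem, I: H\"older estimate}, arXiv:2404.03223.

\end{thebibliography}

\end{document}
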